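\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title[Poisson spacings for a point scatterer]{Poisson spacings for a point scatterer on three-dimensional flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
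We determine the level spacing distribution of a point scatterer on the product of a rational flat $2$-torus with a circle. For most lengths of the circle and most energy scales, the distinct Laplace eigenvalues and the new eigenvalues of the scatterer both have Poisson statistics. In particular there is no level repulsion, in contrast with the cubic torus. The proof is unconditional. It rests on a rigidity theorem for point processes that are self-similar under a set of primes of positive density.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The \v{S}eba billiard in dimension three}
A point scatterer perturbs an integrable quantum system while leaving almost all classical trajectories alone. Since the work of \v{S}eba \cite{Seba}, the main question about this model has been how its levels are spaced. We answer it for a family of three-dimensional flat tori.

Fix a primitive, positive definite, integral binary quadratic form $Q$, and let $\T^2$ be the flat torus whose Laplace eigenvalues are the values of $Q$. The square and hexagonal tori are examples. For irrational $\alpha>0$ consider
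$$\T^3_\alpha=\T^2\times\bigl(\R/2\pi\alpha^{-1/2}\Z\bigr),$$
with eigenvalues $Q(m_1,m_2)+\alpha k^2$, $(m_1,m_2,k)\in\Z^3$. Following \cite{RU}, we call the distinct eigenvalues $0=\eta_0<\eta_1<\cdots$ the \emph{norms}. We write $r_j$ for the multiplicity of $\eta_j$.

A point scatterer is a self-adjoint extension of the Laplacian restricted to functions vanishing near a point \cite{CdV}. The nontrivial extensions are indexed by a phase $\varphi\in(-\pi,\pi)$. Their new eigenvalues $\eta_j^\varphi$ are the zeros of
\begin{equation}\label{secular}
S_\varphi(\lambda)=\sum_{j\ge0}r_j\Bigl(\frac1{\eta_j-\lambda}-\frac{\eta_j}{\eta_j^2+1}\Bigr)-\tan\frac\varphi2\sum_{j\ge0}\frac{r_j}{\eta_j^2+1},
\end{equation}
and satisfy $\eta_{j-1}<\eta_j^\varphi<\eta_j$.

\subsection{Spacing distributions}
Let $\cS$ be the set of positive values of $Q$. By a theorem of Bernays \cite{Bernays}, there is $c_Q>0$ with
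\begin{equation}\label{bernays}
\#\{s\in\cS:s\le x\}\sim c_Q\,x/\sqrt{\log x}.
\end{equation}
The counting function of the norms and their local mean spacing are therefore
\begin{equation}\label{weyl}
N(x)\sim\frac{2c_Q}3\frac{x^{3/2}}{\sqrt{\alpha\log x}},\qquad
\sigma(x):=\frac1{c_Q}\sqrt{\frac{\alpha\log x}{x}}.
\end{equation}
For $\eta_j\ge2$ define the normalized spacings
$$\widehat\delta_j=\frac{\eta_{j+1}-\eta_j}{\sigma(\eta_j)},\qquad
\widehat\delta_j^\varphi=\frac{\eta^\varphi_{j+1}-\eta^\varphi_j}{\sigma(\eta_j)},$$
and their distribution functions
$$P_{\alpha,x}(u)=\frac{\#\{\eta_j\le x:\widehat\delta_j\le u\}}{N(x)},\qquad
P^\varphi_{\alpha,x}(u)=\frac{\#\{\eta_j\le x:\widehat\delta^\varphi_j\le u\}}{N(x)}.$$

For the unperturbed spectrum, the Berry--Tabor conjecture \cite{BT} suggests the Poisson law $1-e^{-u}$. The rigorous literature on flat tori concerns correlations of bounded order \cite{Sarnak,VanderKam,EMM,ABR}; the pair correlation of $3$-tori was treated recently by Kim, Marklof and Welsh \cite{KMW}. Such results do not determine the spacing distribution. For rational $2$-tori, Poisson statistics of the norms have been derived from conjectures of Hardy--Littlewood type \cite{FKR,Heimrath}.

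For the perturbed spectrum, Rudnick and Uebersch\"ar \cite{RU} showed that in dimension two a fixed scatterer leaves the spacing distribution of the norms unchanged. In dimension three they found that $\eta_j-\eta_j^\varphi$ is on average half of the mean spacing, and left the spacing distribution open. In this dimension a fixed scatterer is expected to be strong enough to cause level repulsion \cite{SC}, as in the model of \cite{BGS}. On the cubic torus, Kurlberg \cite{Kurlberg} proved repulsion and Lutsko \cite{Lutsko} found the limiting distribution. We know of no published result that determines either spacing distribution on an irrational $3$-torus.

\subsection{Our results}
Throughout, $\varphi\in(-\pi,\pi)$ is fixed and $\cJ\subset(0,\infty)$ is a compact interval.

\begin{thm}\label{thm:main}
As $Z\to\infty$,
$$\frac1{\log Z}\int_2^Z\int_\cJ\ \sup_{u\ge0}\bigl|P^\varphi_{\alpha,x}(u)-(1-e^{-u})\bigr|\,d\alpha\,\frac{dx}x\longrightarrow0,$$
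and the same holds with $P_{\alpha,x}$ in place of $P^\varphi_{\alpha,x}$.
\end{thm}

Passing to an almost everywhere convergent subsequence gives:

\begin{cor}
For almost every $\alpha$, both $P_{\alpha,x}(u)$ and $P^\varphi_{\alpha,x}(u)$ tend to $1-e^{-u}$ as $x\to\infty$ through a set of upper logarithmic density one. In particular, no other limiting spacing distribution is possible.
\end{cor}

The theorem is a consequence of a statement about the whole local process.

\begin{thm}\label{thm:process}
Choose $\alpha$ uniformly in $\cJ$ and, independently, $\log X$ uniformly in $[\log Y,\log Y+\log\log Y]$. As $Y\to\infty$, each of the point processes
$$\Bigl\{\frac{\eta_j-X}{\sigma(X)}\Bigr\}_j,\qquad \Bigl\{\frac{\eta^\varphi_j-X}{\sigma(X)}\Bigr\}_j$$
converges in distribution to the Poisson process of intensity one.
\end{thm}

The two spectra are linked by the next result, which holds for each individual torus.

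\begin{thm}\label{thm:clump}
Let $\alpha$ be irrational and let $L,\gamma>0$. For all $X$ outside a set of density zero, at least one of the following holds.
\begin{enumerate}
\item[(i)] Every interval $[\eta_j^\varphi,\eta_j]$ within distance $L\sigma(X)$ of $X$ has length at most $\gamma\sigma(X)$.
\item[(ii)] Every interval $[\eta_{j-1},\eta_j^\varphi]$ within distance $L\sigma(X)$ of $X$ has length at most $\gamma\sigma(X)$.
\end{enumerate}
\end{thm}

Thus the new eigenvalues cling to the norms, locally all on the same side. The mean displacement of one half found in \cite{RU} reflects the presence of both alternatives, and is not a sign of repulsion.

Theorem~\ref{thm:main} averages over $\alpha$ and over the energy scale, and our method does not remove either average. It also uses the rational factor $\T^2$ in an essential way. The spacing problem for a flat torus with no such factor remains open.

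\section{Overview of the proof}

\subsection{Our method}
The norms are the numbers $s+\alpha k^2$ with $s\in\cS\cup\{0\}$ and $k\ge0$. A window of a few mean spacings around $X$ meets about $\sqrt{\log X}$ of the progressions $\Z+\alpha k^2$, and we must decide which of the corresponding integers lie in $\cS$. A Hardy--Littlewood conjecture would say that these events are essentially independent. We use two softer facts instead. First, a sieve bounds the $N$-point correlations by $(C_0N)^N$ times their expected size. Second, the norms with $d_1\mid s$ and $d_2\mid k$ form a dilated copy of the norms of another torus in the family.

Suppose that the presence of a level were correlated with its neighbours. A level for which $s$ and $k$ have many divisors lies in many dilated copies, and it inherits the bias from each of them. We show that this confines many such levels to a tiny set, which is determined by a much smaller number of other levels. The sieve bound rules this out.

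The use of dilations by primes to amplify a correlation goes back to Tao \cite{Tao}, and was developed by Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pilatte}. Gaining more dilations from integers with atypically many prime factors is an idea from recent work on two-point correlations \cite{OpenAI,Walsh}. Our last step is in the spirit of the container method \cite{BMS,ST}, and Lemma~\ref{lem:divisors} is in the spirit of \cite{MT}. No result from these papers is used.

\subsection{A limit process}\label{sec:limit}
Let $\cP$ be the set of odd primes that do not divide the discriminant of $Q$ and are represented by the principal form of that discriminant. By the prime ideal theorem there are constants $\kappa\in(0,1]$ and $\kappa'$ with
\begin{equation}\label{mertens}
\sum_{p\in\cP,\ p\le x}\frac1p=\kappa\log\log x+\kappa'+o(1).
\end{equation}

Put $\cZ=\prod_{p\in\cP}\Z_p$ and let $\mu$ be the Haar probability measure on $\cZ^2$. We consider point configurations $\Pi$ in $\R\times\cZ^2$. A point $(t,\xi)$ has \emph{position} $t$ and \emph{label} $\xi=(\xi_1,\xi_2)$. We write $|E|$ for the measure of a set $E$ with respect to $dt\,d\mu$.

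A \emph{dilation} is a pair $D=(d_1,d_2)$ of positive integers composed of primes in $\cP$. It acts on labels coordinatewise. Set
$$|D|=d_1d_2,\qquad \alpha_D=\alpha d_2^2/d_1,\qquad
\Pi^D=\bigl\{(t/|D|,\xi/D):(t,\xi)\in\Pi,\ D\mid\xi\bigr\}.$$

With $H=c_Q^{-1}\sqrt{\log Y}$ and $K=\sqrt{X/\alpha}$, define
$$\Pi_Y(\alpha,X)=\Bigl\{\Bigl(\frac KH(s+\alpha k^2-X),\ (s,k)\Bigr):s\in\cS,\ k\ge1\Bigr\}.$$
Let $X$ be distributed as in Theorem~\ref{thm:process}, and give $\alpha$ the measure $d\alpha/\alpha$ on $(0,\infty)$. Note that $H/K\sim\sigma(X)$. Below, $\sum^{\ne}$ is a sum over ordered tuples of distinct points, and $\Pi[0,L]$ is the number of points with position in $[0,L]$.

\begin{prop}\label{prop:limit}
Every sequence $Y\to\infty$ has a subsequence along which the law of $(\alpha,\Pi_Y)$ converges weakly on each compact range of $\alpha$. The limit has the form $\PP_\alpha\,d\alpha/\alpha$, where for almost every $\alpha$ the law $\PP_\alpha$ has the following properties.
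\begin{enumerate}
\item[(A)] It is invariant under translations in $t$.
\item[(B)] For each dilation $D$, the law of $\Pi^D$ under $\PP_\alpha$ is $\PP_{\alpha_D}$.
\item[(C)] For all $N\ge1$ and all Borel functions $f\ge0$,
$$\E_\alpha\sum\nolimits^{\ne}_{x_1,\dots,x_N\in\Pi}f(x_1,\dots,x_N)\le(C_0N)^N\int f,$$
where $C_0\ge1$ is independent of $N$ and $\alpha$.
\end{enumerate}
Moreover $\E_\alpha\Pi[0,L]=L$ and $\E_\alpha\Pi[0,L]^2\le L^2+L$. The variables $\Pi_Y[0,L]$ are uniformly integrable as $Y\to\infty$, on compact ranges of $\alpha$.
\end{prop}

\subsection{A rigidity theorem}
By (C), the positions of $\Pi$ have bounded correlation functions of all orders. The main step is to show that they are constant.

\begin{thm}\label{thm:rigid}
Let $\cP$ be any set of primes satisfying \eqref{mertens}, and let $(\PP_\alpha)_{\alpha>0}$ be a measurable family of point processes on $\R\times\cZ^2$ satisfying \textup{(A)}, \textup{(B)} and \textup{(C)} for almost every $\alpha$. Then, for almost every $\alpha$, each correlation function of the positions is constant.
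\end{thm}

We prove Proposition~\ref{prop:limit} in \S\ref{sec:prop}, Theorem~\ref{thm:rigid} in \S\ref{sec:rigid} and Theorem~\ref{thm:clump} in \S\ref{sec:clump}. The other results follow from these.

\subsection{Proof of Theorem~\ref{thm:process}}
Take any limit as in Proposition~\ref{prop:limit}, and let $c_N$ be the constant value of the $N$-th correlation function of $\PP_\alpha$. The variable $\Pi[0,L]/L$ has mean $1$ and variance at most $1/L$. By (C), each of its moments stays bounded as $L\to\infty$. Hence all its moments tend to $1$, and so $c_N=1$ for all $N$. These are the correlation functions of the Poisson process, and they determine its law.

The norms with $s=0$ or $k=0$ are too few to matter, so the first process converges as claimed. By Theorem~\ref{thm:clump}, with probability tending to one, the second process is obtained on any bounded window by moving each point of the first by $o(1)$. It therefore has the same limit. \qed

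\subsection{Proof of Theorem~\ref{thm:main}}
By monotonicity it suffices to treat a fixed $u$. Put
$$B_L(\alpha,X)=\frac1L\#\{j:X\le\eta_j\le X+L\sigma(X),\ \widehat\delta_j\le u\}.$$
For $(\alpha,X)$ as in Theorem~\ref{thm:process}, $B_L$ is uniformly integrable and converges in distribution to the same statistic of a Poisson process. The law of large numbers for that process gives
\begin{equation}\label{BL}
\lim_{L\to\infty}\limsup_{Y\to\infty}\E\,|B_L-(1-e^{-u})|=0 .
\end{equation}

Each norm $\eta_j$ is counted by $B_L$ for $X$ in an interval of length $(1+o(1))L\sigma(\eta_j)$. Hence
$$\int_2^xB_L\,\frac{dX}{\sigma(X)}=N(x)\bigl(P_{\alpha,x}(u)+o(1)\bigr),\qquad \int_2^x\frac{dX}{\sigma(X)}\sim N(x),$$
and therefore
$$|P_{\alpha,x}(u)-(1-e^{-u})|\ll x^{-3/2}\int_2^x|B_L-(1-e^{-u})|X^{1/2}\,dX+o(1).$$
Integrate against $d\alpha\,dx/x$ and divide the range of $X$ into intervals $[Y,Y\log Y]$. The claim for $P_{\alpha,x}$ follows from \eqref{BL}.

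Define $B_L^\varphi$ in the same way using $\widehat\delta_j^\varphi$. Throughout the window, with probability tending to one, either $\widehat\delta^\varphi_j=\widehat\delta_j+o(1)$ or $\widehat\delta^\varphi_j=\widehat\delta_{j-1}+o(1)$, according to the alternative in Theorem~\ref{thm:clump}. Then $|B_L^\varphi-B_L|\le1/L$ with probability tending to one. So \eqref{BL} holds for $B_L^\varphi$ too, and the same argument applies. \qed

\section{Proof of Proposition~\ref{prop:limit}}\label{sec:prop}

\subsection{The values of $Q$}
For $p\in\cP$ and $s\ge1$ we have
\begin{equation}\label{invariance}
s\in\cS\iff ps\in\cS .
\end{equation}
To see this, realize $Q$ as the normalized norm on an invertible ideal $\mathfrak a$ of a quadratic order, and write $p=\varpi\bar\varpi$ in that order. Multiplication by $\varpi$ multiplies $Q$ by $p$. Conversely, the two isotropic lines of $Q$ modulo $p$ are the images of $\varpi\mathfrak a$ and $\bar\varpi\mathfrak a$. So a vector whose value is divisible by $p$ can be divided by $\varpi$ or by $\bar\varpi$.

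Call an odd prime \emph{inert} if the discriminant of $Q$ is a non-residue modulo it. Inert primes have density $1/2$ and do not lie in $\cP$. No element of $\cS$ is divisible by an inert prime exactly once.

We use the upper bound sieve in the following form \cite[Theorem 6.9]{FI}. Suppose that the local densities $g(p)$ satisfy
$$\prod_{y\le p<z}(1-g(p))^{-1}\le C\Bigl(\frac{\log z}{\log y}\Bigr)^N\qquad(2\le y<z).$$
Then sifting a sequence of size $Z$ by the primes below $z$ leaves at most $(1+C^{10})Z\prod_{p<z}(1-g(p))$ elements, plus the sum of the absolute remainders for moduli up to $z^{9N+1}$.

\begin{lem}\label{lem:sieve}
Let $M$ be composed of primes in $\cP$, and let $s_1,\dots,s_N$ be distinct integers. If $Z$ is large in terms of $N$, then
$$\#\{1\le n\le Z:s_i+Mn\in\cS\text{ for all }i\}\le(C_1N)^N\frac Z{(\log Z)^{N/2}}\max_{i<j}\Upsilon(s_i-s_j).$$
Here $C_1$ depends only on $Q$, the maximum is $1$ when $N=1$, and $\Upsilon(h)=\prod(1+2N^3/p)$, the product being over the inert primes $p>4N^3$ that divide $h$.
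\end{lem}

\begin{proof}
Let $z^{9N+1}=Z^{1/10}$. For each inert $p$ with $4N^3<p<z$, remove the classes $n\bmod p^2$ for which $p$ divides some $s_i+Mn$ exactly once. Their density satisfies $g(p)\le N/p$, so the sieve hypothesis holds with $C=e^{O(N)}$. The remainder for the modulus $d$ is at most $d^2$, and the remainders total at most $Z^{3/10}$.

If $p$ divides no difference $s_i-s_j$, then $g(p)=N(p-1)/p^2$. Summing over the sifting primes only,
$$\prod_p(1-g(p))\le e^{O(N)}\Bigl(\frac{\log 4N^3}{\log z}\Bigr)^{N/2}\prod_{i<j}\exp\Bigl(N\sum_{p\mid s_i-s_j}\frac1p\Bigr).$$
The last product has at most $N^2$ factors, so it is at most $\max_{i<j}\Upsilon(s_i-s_j)$.
\end{proof}

\subsection{Pairs}
Fix $\alpha_0>0$ and a small $\eps>0$. For $Y\le x\le Y\log Y$, let $(\alpha,X)$ be uniform in the box $[\alpha_0,(1+\eps)\alpha_0]\times[x,(1+\eps)x]$. Up to a factor $1+O(\eps)$, the measure of \S\ref{sec:limit} is an average of such measures. It therefore suffices to prove upper bounds on boxes, uniformly in $x$.

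Put $K_0=\sqrt{x/\alpha_0}$ and $y_k=X-\alpha k^2$. The point with label $(s,k)$ has position $(s-y_k)K/H$, where $K=(1+O(\eps))K_0$. In a bounded range of positions, each $k$ contributes at most one point, and only $k\le(1+O(\eps))K_0$ occur. The expected number of such points with $k<K_0^{1/2}$ is $O(HK_0^{-1/2})$, and we discard them. From now on $k,l\in[K_0^{1/2},2K_0]$.

\begin{lem}\label{lem:pairs}
Let $k\ne l$, and let $U,U'\subset[-\frac12,\frac12]$ be intervals. For $g:\Z^2\to[0,\infty)$ define $\langle g\rangle$ by
$$\E\sum_{s,s'\in\Z}g(s,s')\one(s-y_k\in U,\ s'-y_l\in U')=|U||U'|\langle g\rangle .$$
Fix $N$ and $M$ as in Lemma~\ref{lem:sieve}, and let $\chi$ be the indicator of a class in $(\Z/M\Z)^2$. Then, uniformly as $Y\to\infty$:
\begin{enumerate}
\item[(i)] $\langle\chi\rangle=M^{-2}+o(1)$;
\item[(ii)] $\langle\chi(s,s')\Upsilon(s-s')\rangle\le3M^{-2}$;
\item[(iii)] $\langle\one_{\cS\times\cS}\rangle\ll H^{-2}$, and $\langle\one_{\cS\times\cS}\rangle\le(1+o(1))H^{-2}$ if $|k^2-l^2|\ge\eps K_0^2$.
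\end{enumerate}
\end{lem}

\begin{proof}
The pair $(y_k,y_l)$ is uniform on a parallelogram. On it, $y_k-y_l$ runs over an interval of length $\eps\alpha_0|k^2-l^2|\gg_{\eps,\alpha_0}K_0^{1/2}$. For each value of this difference, $y_k$ runs over an interval of length $\eps x$. The quantity $\langle g\rangle$ is an average, over translates of the parallelogram, of the sum of $g$ over the lattice points in the translate divided by the area. This gives (i).

For (ii), expand $\Upsilon$ as a sum over divisors, all of which are coprime to $M$. Its mean over the relevant progression is at most
$$\prod_{p>4N^3}\Bigl(1+\frac{2N^3}{p^2}\Bigr)+O\bigl(K_0^{-1/2}(\log x)^{2N^3}\bigr)\le 2+o(1).$$

For the first bound in (iii), note that $s$ lies in an interval of length $O(\eps x)$. Given $s$, the variable $s'$ lies in an interval of length $O(\eps\alpha_0|k^2-l^2|)$. Apply Lemma~\ref{lem:sieve} with $N=1$ to both. If $|k^2-l^2|\ge\eps K_0^2$, then the parallelogram scaled by $1/x$ lies in a compact family of non-degenerate parallelograms, and the second bound follows from \eqref{bernays}.
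\end{proof}

Sum (iii) over $k\ne l$, with $|U|=|U'|=(1+O(\eps))LH/K_0$. There are $O(\eps^{1/2}K_0^2)$ pairs with $|k^2-l^2|<\eps K_0^2$. Thus the second factorial moment of $\Pi_Y[0,L]$ is at most $L^2(1+O(\eps^{1/2}))+o(1)$. In the full average over $X$, the first moment tends to $L$ by \eqref{weyl}.

This proves tightness and uniform integrability. Letting $\eps\to0$, it also proves the two moment statements in Proposition~\ref{prop:limit}, on average over any interval of $\alpha$. They then hold for almost every $\alpha$.

\subsection{The correlation bound}
Fix $N$ and $M$. For $1\le i\le N$, let $E_i$ be the product of a bounded open interval $I_i$ with the set of labels congruent to $(b_i,b_i')$ modulo $M$. Thus $|E_i|=|I_i|/M^2$. Let $I_i^+$ be the concentric interval of twice the length. If $\eps$ is small enough, every point of $\Pi_Y\cap E_i$ has its $k$ in the set
$$\mathcal K_i=\bigl\{k\equiv b_i'\bmod M:\ s_k-y_k\in I_i^+H/K_0\text{ for some integer }s_k\equiv b_i\bmod M\bigr\},$$
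and its label is $(s_k,k)$.

The mean of $\#\mathcal K_i$ is asymptotic to $4H|E_i|$, which tends to infinity. By Lemma~\ref{lem:pairs}(i), its variance is $o(H^2)$. Hence the event $\mathcal E$ that $\#\mathcal K_i\le6H|E_i|$ for all $i$ has probability $1-o(1)$.

Replacing $X$ by $X+Mn$ preserves the sets $\mathcal K_i$ and replaces each $s_k$ by $s_k+Mn$. We may assume that $\eps x$ is a multiple of $M$. Condition on $\alpha$ and on $X\bmod M$, and apply Lemma~\ref{lem:sieve} with $Z=\eps x/M$; distinct values of $k$ give distinct $s_k$. The expected number of tuples of distinct points in $E_1\times\dots\times E_N$, on the event $\mathcal E$, is at most
$$\Bigl(\frac{C_2N}H\Bigr)^N\E\Bigl[\one_{\mathcal E}\sum\nolimits^{\ne}_{k_i\in\mathcal K_i}\ \max_{i<j}\Upsilon(s_{k_i}-s_{k_j})\Bigr].$$
For $N\geq2$, bound the maximum by the sum over $i<j$. In each term, use the definition of $\mathcal E$ for the other $N-2$ indices and Lemma~\ref{lem:pairs}(ii) for the pair $i,j$. The result is at most $(C_0N)^N\prod_i|E_i|$, where $C_0$ depends only on $Q$. The case $N=1$ is immediate.

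By Fatou's lemma, this bound holds in the limit on average over every interval of $\alpha$. Countably many sets of the form $E_i$ generate the topology, so (C) follows for almost every $\alpha$.

\subsection{The symmetries}
The substitution $X\mapsto X+uH/K$ changes the law of $X$ by $o(1)$ in total variation. It translates $\Pi_Y$ by $-u$, up to a rescaling by $1+o(1)$. This gives (A).

Next, \eqref{invariance} gives the exact identity
$$\Pi_Y(\alpha,X)^D=\Pi_Y(\alpha_D,X/d_1).$$
The substitution $X\mapsto X/d_1$ changes the law of $X$ by $o(1)$, and $\alpha\mapsto\alpha_D$ preserves $d\alpha/\alpha$. The map $\Pi\mapsto\Pi^D$ is continuous, because $D\cZ^2$ is both open and closed. This gives (B) and completes the proof. \qed

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

Put $\lambda_0=\kappa\log2<1$. Fix $a\ge1$ and an integer $I$ with
\begin{equation}\label{aI}
(1+a)^{\lambda_0/2}\ge4,\qquad I\ge4(1+a)\log(1+a)+1 .
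\end{equation}
For a large parameter $\ell$ and a constant $A\geq1$, we use three disjoint sets of primes in $\cP$:
\begin{align*}
\cF&=\{p\in\cP:\ \ell^{1/4}<\log p\le2\ell^{1/4}\},\\
\cR&=\{p\in\cP:\ \ell^{1/2}<\log p\le\ell\},\\
\cT&=\{p\in\cP:\ (2A+3)\ell<\log p\le(4A+6)\ell\}.
\end{align*}
By \eqref{mertens}, the sums of $1/p$ over $\cF$ and over $\cT$ tend to $\lambda_0$. We write $\Omega_\cF(\xi)=\sum_{p\in\cF}v_p(\xi_1)$, and similarly $\Omega_\cT(\xi)$. As usual, $\omega(r)$ is the number of prime factors of $r$.

The three sets play different roles. The primes in $\cF$ distinguish a point from its neighbours. Those in $\cR$ supply dilations on $\asymp\ell$ different scales, which gives a probability $e^{-c\ell}$. Those in $\cT$ raise this probability to a large power.

\subsection{Divisors on all scales}
Let $q$ be a random squarefree product of primes in $\cR$, with probability
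$$\pi_\cR(q)=\frac{a^{\omega(q)}}{qZ_\cR},\qquad Z_\cR=\prod_{p\in\cR}\Bigl(1+\frac ap\Bigr).$$
Let $u$ be the $\cR$-part of an independent Haar-random element of $\cZ$, and put $r=qu$. Given a squarefree $r$, the conditional law of $q$ on the divisors of $r$ is
$$\pi(q\,|\,r)=a^{\omega(q)}(1+a)^{-\omega(r)}.$$

\begin{lem}\label{lem:divisors}
For every $\delta>0$ there is $A\geq1$ such that, for all large $\ell$, there is a set of \emph{good} pairs $(q,r)$ of probability at least $1-\delta$ with the following properties.
\begin{enumerate}
\item[(i)] If $(q,r)$ is good, then $r$ is squarefree, $r\le e^{A\ell}$ and $\omega(r)\le(1+a)\log\ell$.
\item[(ii)] For all $r$ and all $y>0$, the sum of $\pi(q\,|\,r)$ over the good pairs with $y\le q\le2y$ is at most $A/\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The integer $r$ is squarefree with probability $1-o(1)$, and we condition on this. Then the primes $p\in\cR$ divide $r$ independently with probability $(1+a)/(p+1+a)$. Each prime of $r$ goes to $u$ independently with probability $1/(1+a)$. We have $\E\log r\ll\ell$, and $\omega(r)$ has mean and variance at most $\frac12(1+a)\log\ell+O(1)$. So (i) holds with probability close to $1$ when $A$ is large.

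Let $i_0$ be the least integer with $2^{-i_0}\ell\le\ell^{1/2}$. For $0\le i\le i_0$, let $n_i$ count the primes $p\mid u$ with $\log p>2^{-i}\ell$. Its mean is $\lambda_0i+O(1)$. Call $u$ \emph{regular} if $n_i\ge\lambda_0i/2-B$ for all $i\le i_0$. Since $\E e^{-n_i}\le\exp(-(1-e^{-1})\E n_i)$ and $1-e^{-1}>\frac12$, the probability that $u$ is not regular is $O(e^{-B})$. Fix $B$ large in terms of $\delta$.

Let $u'$ be a second sample of $u$, conditionally independent given $r$. We claim that
\begin{equation}\label{collision}
\PP\bigl(u\text{ regular},\ |\log u-\log u'|\le1\bigr)\ll_B1/\ell .
\end{equation}
Let $i\le i_0$ be the largest index such that $u$ and $u'$ have the same prime factors with $\log p>2^{-i}\ell$. Each prime of $u$ divides $u'$ with probability $1/(1+a)$. By \eqref{aI}, the probability that $u$ and $u'$ agree on these primes and that $n_i\ge\lambda_0i/2-B$ is at most $(1+a)^B4^{-i}$. For $i=i_0$ this is $O_B(1/\ell)$.

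For $i<i_0$, the remaining primes are independent of that event. Let $\Sigma$ be their contribution to $\log u-\log u'$. We need $|\Sigma|\le1$, and some $p$ with $2^{-i-1}\ell<\log p\le2^{-i}\ell$ must divide exactly one of $u,u'$. Let $\Sigma_p$ be $\Sigma$ with the term of $p$ omitted. Independently of $\Sigma_p$, we have $\Sigma=\Sigma_p$ with probability at least $1/2$. So the probability in question is at most
$$\sum_{p,\pm}\frac1p\,\PP(|\Sigma_p\pm\log p|\le1)\le2\,\E\sum_{p,\pm}\frac{\one(|\Sigma\pm\log p|\le1)}p\ll\frac{2^i}\ell,$$
by Chebyshev's upper bound for primes. Summing $4^{-i}2^i/\ell$ over $i$ proves \eqref{collision}.

Declare $(q,r)$ good if it satisfies (i), if $u=r/q$ is regular, and if the conditional probability given $(u,r)$ that $|\log u'-\log u|\le1$ is at most $A/\ell$. By \eqref{collision} and Markov's inequality, the good pairs have probability at least $1-\delta$ when $A$ is large. Property (ii) holds because $\log2<1$.
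\end{proof}

\subsection{A deviation inequality}
A \emph{wave of length $y$} is a function $F(t)=\Psi'(t/y)$, where $|\Psi|,|\Psi'|,|\Psi''|\le1$. Let $\mathsf E_j$ denote averaging over the dyadic intervals of length $2^j$. Fix an integer $\rho\ge1$. For a wave of length $y\in[2^j,2^{j+1})$ put
$$\widetilde F=\mathsf E_{j-\rho}F-\mathsf E_{j+\rho}F .$$
The bounds on $\Psi''$ and $\Psi$ give $|F-\mathsf E_{j-\rho}F|\le2^{-\rho}$ and $|\mathsf E_{j+\rho}F|\le4\cdot2^{-\rho}$. Hence
\begin{equation}\label{tilde}
|F-\widetilde F|\le5\cdot2^{-\rho},\qquad|\widetilde F|\le2 .
\end{equation}

\begin{lem}\label{lem:azuma}
Let $W$ be a power of $2$, and let $F_\nu$ be finitely many waves of lengths $y_\nu\le2^{-\rho}W$. Suppose that the weights $\theta_\nu\ge0$ satisfy $\sum\theta_\nu\le A$, and $\sum_{y\le y_\nu<2y}\theta_\nu\le A^2/\ell$ for every $y$. Then for $\tau>0$,
$$\meas\Bigl\{t\in[0,W]:\sum\theta_\nu\widetilde F_\nu(t)>\tau\Bigr\}\le W\exp\Bigl(-\frac{\tau^2\ell}{32\rho^2A^3}\Bigr).$$
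\end{lem}

\begin{proof}
Each $\widetilde F_\nu$ is a sum of $2\rho$ consecutive differences $(\mathsf E_i-\mathsf E_{i+1})F_\nu$. Collecting the terms with the same $i$ writes $\sum\theta_\nu\widetilde F_\nu$ as a sum of martingale differences on $[0,W]$. They are bounded by constants $c_i$ with $c_i\le4\rho A^2/\ell$ and $\sum c_i\le4\rho A$. Apply Azuma's inequality.
\end{proof}

\subsection{Separating a point from its neighbours}
Let $n\ge1$, and let $\phi\in C_c^\infty(\R^n)$ be supported in $[-R_0,R_0]^n$. For a locally finite set $\Gamma\subset\R$ put
$$\Phi_\Gamma(t)=\sum\nolimits^{\ne}_{t_1,\dots,t_n\in\Gamma}\phi(t_1-t,\dots,t_n-t).$$
Define
$$\Theta(\alpha)=\E_\alpha\sum_{x=(t,\xi)\in\Pi,\ 0\le t\le1}\Phi'_{\Pi\setminus x}(t),$$
where $\Pi\setminus x$ stands for the positions of the other points.

It suffices to show that $\Theta=0$ almost everywhere, for every $n$ and $\phi$. Indeed, by (A) and a countable dense choice of $\phi$, this says that the $(n+1)$-point correlation function has derivative zero in its first variable, as a distribution. Being symmetric, it is then constant.

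Suppose that $\Theta$ does not vanish almost everywhere. After multiplying $\phi$ by a constant, there is a Borel set $\cI\subset[\alpha_0,2\alpha_0]$ with $\int_\cI\Theta\,d\alpha/\alpha\ge2$. We derive a contradiction.

For an integer $J\ge1$, let $w(\xi)$ be the indicator of the event $\{\Omega_\cF=0,\ \Omega_\cT=J-1\}$, divided by its measure $\mu_0$. Let $\Gamma(\Pi)$ be the set of positions of the points with $\Omega_\cF=I$.

\begin{lem}\label{lem:mark}
There are $\eps\in(0,1)$ and a translation-equivariant Borel map $\Gamma\mapsto\Psi_\Gamma$ with the following properties. The functions $\Psi_\Gamma,\Psi'_\Gamma,\Psi''_\Gamma$ are bounded by $1$, and near $t$ they depend only on the points of $\Gamma$ within distance $4R_0$ of $t$. For any $A$ and $J$ there are arbitrarily large $\ell$ such that
\begin{equation}\label{base}
\int_\cI\E_\alpha\sum_{(t,\xi)\in\Pi,\ 0\le t\le1}w(\xi)\Psi'_{\Gamma(\Pi)}(t)\,\frac{d\alpha}\alpha\ge\eps .
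\end{equation}
\end{lem}

It is essential that $\eps$ does not depend on $A$ or $J$.

\begin{proof}
Consider the $R$ values $\ell=16^b\ell_0$, $1\le b\le R$, with $\ell_0$ large. The corresponding sets $\cF$ and $\cT$ are all disjoint. For each $b$ put $\beta=\mu(\Omega_\cF=I)$ and
$$w_b(\xi^{(0)},\dots,\xi^{(n)})=w(\xi^{(0)})\,\beta^{-n}\prod_{i=1}^n\one\bigl(\Omega_\cF(\xi^{(i)})=I\bigr).$$
As $\ell_0\to\infty$, we have $\beta\to\beta_\infty=e^{-\lambda_0}\lambda_0^I/I!$, and $\mu_0$ tends to a positive limit depending on $J$. So under $\mu^{n+1}$ the $w_b$ are independent, with mean $1$ and variance $O_J(1)$.

The quantity $\Theta$ is an expected sum over $(n+1)$-tuples of distinct points. By (C) and Cauchy--Schwarz, inserting the weight $R^{-1}\sum_bw_b$ changes $\int_\cI\Theta\,d\alpha/\alpha$ by $O_J(R^{-1/2})$. Take $R$ so large that this is at most $1$. Then for some $b$,
$$\int_\cI\E_\alpha\sum_{0\le t\le1}w(\xi)\Phi'_{\Gamma(\Pi)}(t)\,\frac{d\alpha}\alpha\ge\beta^n\ge\frac12\beta_\infty^n .$$
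Here we used that a point with $w(\xi)\ne0$ does not contribute to $\Gamma(\Pi)$.

Let $\Gamma^\flat$ consist of the points of $\Gamma$ that have at most $K_1$ points of $\Gamma$ within distance $2R_0$. An interval of length $2R_0$ contains at most $K_1$ points of $\Gamma^\flat$. So $\Phi_{\Gamma^\flat}$ and its first two derivatives are $O(K_1^n)$.

If $\Gamma$ has $\nu$ points within distance $3R_0$ of $t$, then $|\Phi'_\Gamma(t)-\Phi'_{\Gamma^\flat}(t)|\ll\nu^{n+1}/K_1$. By (C) and $\int w\,d\mu=1$, replacing $\Gamma$ by $\Gamma^\flat$ therefore changes the last integral by $O(1/K_1)$, uniformly in $A$, $J$ and $\ell$. Fix $K_1$ large, and let $\Psi_\Gamma$ be a small constant multiple of $\Phi_{\Gamma^\flat}$.
\end{proof}

We can now fix the remaining constants, in this order. Take $A$ from Lemma~\ref{lem:divisors} with $\delta=\eps/(6C_0)$. Put $\eps_0=\eps/(28A+32)$, and choose $\rho$ with $5\cdot2^{-\rho}AC_0\le\eps_0$. Put
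\begin{equation}\label{constants}
\tau=\frac{\eps_0}{4C_0(1+2A)},\qquad c=\frac{\tau^2}{32\rho^2A^3},
\end{equation}
and choose $J$ with $c\tau J\ge10(6A+9)$.

Finally, let $\ell\to\infty$ through values for which \eqref{base} holds. Put $m=\lfloor\ell^{1/2}\rfloor$, and let $W$ be a power of $2$ with $e^{(6A+8)\ell}\le W\le2e^{(6A+8)\ell}$.

\subsection{Averaging over dilations}
Let $h_j$ be the sum of $1/f$ over the products $f$ of $j$ primes from $\cF$, with repetitions allowed. Put $Z_\cT=\sum_{p\in\cT}1/p$. We use the random dilation
$$D=(fqp,\ q'),$$
whose four constituents are independent and chosen as follows:
\begin{itemize}
\item $f$ is a product of $m$ primes from $\cF$, chosen with probability $1/(fh_m)$;
\item $q$ and $q'$ have the law $\pi_\cR$;
\item $p\in\cT$ is chosen with probability $1/(pZ_\cT)$.
\end{itemize}
Write $\pi(D)$ for its law. Note that $f\le e^{2m\ell^{1/4}}\le e^\ell$.

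Let $F_D(t)=\Psi'_{\Gamma(\Pi^D)}(t/|D|)$, which is a wave of length $|D|$. By (A) and (B), inequality \eqref{base} says that for each $D$,
\begin{equation}\label{lifted}
\int\one_\cI(\alpha_D)\,\frac{|D|}W\,\E_\alpha\sum_{\substack{(t,\xi)\in\Pi\\0\le t\le W,\ D\mid\xi}}w(\xi/D)F_D(t)\,\frac{d\alpha}\alpha\ge\eps .
\end{equation}
We average this against $\pi(D)$. The weights
$$\pi(D)|D|\,\one(D\mid\xi)\,w(\xi/D)\,d\mu(\xi)$$
define a probability measure on pairs $(D,\xi)$. It is the law of $(D,D\xi')$, where $\xi'$ is independent of $D$ and has law $w\,d\mu$.

Let $r$ and $r'$ be the $\cR$-parts of $\xi_1$ and $\xi_2$. Under this measure, $(q,r)$ and $(q',r')$ are both distributed as in Lemma~\ref{lem:divisors}. Keep only the pairs $(D,\xi)$ for which both of these are good and the $\cT$-part of $\xi_1$ is squarefree. The discarded pairs have probability at most $2\delta+o(1)\le\eps/(2C_0)$. By (C) with $N=1$, they contribute at most $\eps/2$ to the average of \eqref{lifted}.

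For the pairs that remain,
\begin{equation}\label{Dsize}
e^{(2A+3)\ell}\le|D|\le e^{(6A+7)\ell},
\end{equation}
and $\alpha_D\in\cI$ confines $\log\alpha$ to a fixed interval of length at most $(7A+8)\ell$. So there is an $\alpha$, satisfying (C), at which the averaged integrand is at least $2\eps_0/\ell$. We fix this $\alpha$ and write $\E$ for $\E_\alpha$.

Let $\cZ_0$ be the set of labels such that $\Omega_\cF=m$, the parts $r$ and $r'$ satisfy Lemma~\ref{lem:divisors}(i), and the $\cT$-part of $\xi_1$ is a product $p_1\cdots p_J$ of distinct primes. Every remaining label lies in $\cZ_0$. For $\xi\in\cZ_0$ put $z=(f,r,r')$, where $f$ is the $\cF$-part of $\xi_1$. There are at most $e^{(2A+1)\ell}$ possible values of $z$. The dilations contributing at $\xi$ are the $(fqp_i,q')$ with $q\mid r$, $q'\mid r'$ and $1\le i\le J$.

Define
\begin{align*}
V(\xi)&=\one_{\cZ_0}(\xi)\,\frac{J(1+a)^{\omega(r)+\omega(r')}}{\mu_0h_mZ_\cT Z_\cR^2},\\
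G(t,z,p)&=\ell\sum_{(q,r),(q',r')\text{ good}}\pi(q\,|\,r)\,\pi(q'\,|\,r')\,\one_\cI(\alpha_D)\,\widetilde F_D(t),
\end{align*}
where the sum is over $q,q'$ and $D=(fqp,q')$. The function $V$ is the density on $\cZ_0$ of the law of $D\xi'$, so $\int V\,d\mu\le1$.

The coefficients of the waves in $G$ satisfy the hypotheses of Lemma~\ref{lem:azuma}. Indeed, given $q'$, the condition $\alpha_D\in\cI$ puts $q$ in an interval $[y,2y]$. By Lemma~\ref{lem:divisors}(ii), the total weight is at most $A$. If $|D|$ is also restricted to a dyadic range, then $|D|\alpha_D=\alpha q'^3$ puts $q'$ in such an interval too, and the weight is at most $A^2/\ell$. Therefore $|G|\le2A$ and
\begin{equation}\label{tail}
\meas\{t\in[0,W]:G(t,z,p)>\tau\}\le We^{-c\ell}
\end{equation}
for all $z$ and $p$, and for every configuration $\Pi$.

By \eqref{tilde} and the choice of $\rho$, replacing $F_D$ by $\widetilde F_D$ costs at most $\eps_0$ after multiplication by $\ell$. We arrive at
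\begin{equation}\label{bias}
\frac1W\,\E\sum_{(t,\xi)\in\Pi,\ 0\le t\le W}V(\xi)\,\frac1J\sum_{i=1}^JG(t,z,p_i)\ge\eps_0 .
\end{equation}

\subsection{Few points determine $G$}
By \eqref{Dsize} and Lemma~\ref{lem:mark}, the functions $G(\cdot,z,p)$ on $[0,W]$ depend on $\Pi$ only through
$$\Pi^*=\{(t,\xi)\in\Pi:\ -W\le t\le2W,\ \Omega_\cF(\xi)=m+I\}.$$
Put $\lambda_\cF=\sum_{p\in\cF}1/p$. For $1\le j\le m+I$ we have
$$\frac{\lambda_\cF^j}{j!}\le h_j\le\Bigl(\frac{\lambda_\cF}j\Bigr)^j\prod_{p\in\cF}\Bigl(1-\frac j{\lambda_\cF p}\Bigr)^{-1}\ll\sqrt j\,\frac{\lambda_\cF^j}{j!}.$$
Hence $h_{m+I}\ll m^{1/2-I}h_m$ and $1/h_m=e^{o(\ell)}$.

By Lemma~\ref{lem:divisors}(i), $V$ is bounded by $V_0=C\ell^{2(1+a)\log(1+a)}/h_m$ for a suitable constant $C$. For large $\ell$ we have $1\le V_0\le e^\ell$. Since $\mu(\Omega_\cF=m+I)\le h_{m+I}$, the choice of $I$ in \eqref{aI} gives
\begin{equation}\label{few}
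\E\,\#\Pi^*\le3C_0Wh_{m+I}=o(W/V_0).
\end{equation}

\subsection{A small set containing many points}
For each $z$ let
$$\mathcal B_z=\Bigl\{t\in[0,W]:\sum_{p\in\cT,\ G(t,z,p)>\tau}\frac1p>e^{-c\ell/2}\Bigr\}.$$
Since $Z_\cT\le1$, the bound \eqref{tail} and Markov's inequality give $\meas\mathcal B_z\le We^{-c\ell/2}$.

We first show that the points with $t\in\mathcal B_z$ are negligible. By \eqref{Dsize}, each $\mathcal B_z$ is a union of dyadic intervals of a fixed length $h\gg e^{(2A+3)\ell}$. A \emph{cell} is a pair consisting of a dyadic interval of length $h$ in $[0,W]$ and a value of $z$.

For a cell $\mathcal C$, let $U_{\mathcal C}$ be the sum of $V(\xi)$ over the points of $\Pi$ in $\mathcal C$, and put $v_{\mathcal C}=\int_{\mathcal C}V\,dt\,d\mu$. By (C),
$$\E U_{\mathcal C}^2\le4C_0^2v_{\mathcal C}^2+C_0V_0v_{\mathcal C}.$$
There are at most $We^{(2A+1)\ell}/h=o(W/V_0)$ cells, so $\sum_{\mathcal C}\E U_{\mathcal C}^2/v_{\mathcal C}\ll W$. Call a cell \emph{bad} if its interval lies in $\mathcal B_z$. For every configuration, the bad cells have $\sum v_{\mathcal C}\le We^{-c\ell/2}$. By Cauchy--Schwarz,
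\begin{equation}\label{badcells}
\E\sum_{\mathcal C\text{ bad}}U_{\mathcal C}\ll We^{-c\ell/4}.
\end{equation}

Now let $E=E(\Pi^*)$ be the set of $(t,\xi)\in[0,W]\times\cZ_0$ such that $t\notin\mathcal B_z$ and $G(t,z,p_i)>\tau$ for at least $\tau J$ indices $i$. Given $z$, the primes $p\in\cT$ divide $\xi_1$ independently with probability $1/p$. The probability of having at least $j$ prime factors from a set whose reciprocals sum to at most $\theta$ is at most $\theta^j$. By the choice of $J$,
\begin{equation}\label{small}
|E|\le We^{-c\tau J\ell/2}\le W^{-4}.
\end{equation}
This holds whatever finite configuration is substituted for $\Pi^*$.

Outside $E$ and the bad cells we have $J^{-1}\sum_iG(t,z,p_i)\le\tau(1+2A)$. By \eqref{constants}, such points contribute at most $\eps_0/4$ to \eqref{bias}. Put $U=\sum_{(t,\xi)\in\Pi\cap E}V(\xi)$ and $\eps_1=\eps_0/(8A)$. From \eqref{bias}, \eqref{badcells} and $|G|\le2A$ we get $\E U\ge2\eps_1W$.

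By (C), $\E U^2\le4C_0^2W^2+C_0V_0W\le5C_0^2W^2$. Hence $U\ge\eps_1W$ with probability at least $\eps_1^2/(5C_0^2)$. Put $N=\lceil\eps_1W/V_0\rceil$, so that $1\le N\le W$. In view of \eqref{few}, for large $\ell$,
\begin{equation}\label{lower}
\PP_\alpha\bigl(\#\Pi^*\le N,\ \#(\Pi\cap E(\Pi^*))\ge N\bigr)\ge\frac{\eps_1^2}{10C_0^2}.
\end{equation}

\subsection{Conclusion}
The points of $E$ have $\Omega_\cF=m$, so they are distinct from those of $\Pi^*$. On the event in \eqref{lower}, for some $N'\le N$, there are therefore $N'+N$ distinct points of $\Pi$ with the following properties. The first $N'$ points $y_1,\dots,y_{N'}$ have positions in $[-W,2W]$, and the other $N$ lie in $E(\{y_1,\dots,y_{N'}\})$.

We bound the expected number of such tuples by (C), integrating first over the last $N$ points and using \eqref{small}. The probability in \eqref{lower} is at most
$$\sum_{N'=0}^N\bigl(C_0(N+N')\bigr)^{N+N'}(3W)^{N'}W^{-4N}\le(N+1)\Bigl(\frac{12C_0^2}W\Bigr)^N .$$
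This tends to zero as $\ell\to\infty$, contradicting \eqref{lower}. Theorem~\ref{thm:rigid} is proved. \qed

\section{Proof of Theorem~\ref{thm:clump}}\label{sec:clump}

Let $X$ be uniform in $[x,2x]$. Since $L$ and $\gamma$ are arbitrary, we may replace $\sigma(X)$ by $\sigma=\sigma(x)$. We show that $S_\varphi(X)$ is usually of size at least comparable to $\sqrt x$, and that near $X$ the function $S_\varphi$ varies by much less, except very close to its poles. Implied constants may depend on $Q$ and $\alpha$. We use Weyl's law $\sum_{\eta_j\le x}r_j\asymp x^{3/2}$.

\begin{lem}\label{lem:boole}
For every $\eps>0$ we have $\PP(|S_\varphi(X)|\le\eps\sqrt x)\ll\eps$.
\end{lem}

\begin{proof}
This is a weak form of the Cauchy law for Herglotz functions; compare \cite{AW}. Put $\theta=\eps\sqrt x$. The function $\Im\bigl(-1/(S_\varphi+i\theta)\bigr)$ is positive, bounded and harmonic in the upper half-plane. Its boundary values are $\theta/(S_\varphi^2+\theta^2)$. The Poisson formula at $x+ix$ gives
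$$\frac1x\int_x^{2x}\frac{\theta\,dX}{S_\varphi(X)^2+\theta^2}\ll\frac1{\Im S_\varphi(x+ix)}\ll\frac1{\sqrt x}.$$
The integrand is at least $1/(2\theta)$ wherever $|S_\varphi(X)|\le\theta$.
\end{proof}

The mean multiplicity of a norm is of order $\sqrt{\log x}$. The typical multiplicity is much smaller, and this is the reason for the absence of repulsion.

\begin{lem}\label{lem:light}
For fixed $R$, we have $\sum_{|\eta_j-X|\le R\sigma}r_j=o(\sqrt{\log x})$ in probability.
\end{lem}

\begin{proof}
Let $r_Q(s)$ be the number of representations of $s$ by $Q$, and let $b(n)$ be the number of ideals of norm $n$ in the associated quadratic field. Completing the square gives $r_Q(s)\le6\,b(4Q(1,0)s)$. We have $b(p)=2$ for split primes and $b(p)=0$ for inert primes. The standard upper bound for sums of nonnegative multiplicative functions \cite[Theorem 01]{HT} gives
$$\sum_{s\le x}r_Q(s)^{1/2}\ll\frac x{\log x}\exp\Bigl(\sum_{p\le x}\frac{b(p)^{1/2}}p\Bigr)\ll x(\log x)^{1/\sqrt2-1}.$$
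Since $\alpha$ is irrational, the norm $s+\alpha k^2$ has multiplicity at most $2r_Q(s)$. Hence
$$\E\Bigl(\sum_{|\eta_j-X|\le R\sigma}r_j\Bigr)^{1/2}\le\frac{2R\sigma}x\sum_{\eta_j\le4x}r_j^{1/2}\ll R(\log x)^{1/\sqrt2-1/2}.$$
The lemma follows because $1/\sqrt2-1/2<1/4$.
\end{proof}

The assertion of the theorem gets stronger as $\gamma$ decreases, so we may take $\gamma$ as small as we wish. Let $\mathcal U$ be the set of $\lambda\in[X-(L+\gamma)\sigma,X+(L+\gamma)\sigma]$ at distance at least $\gamma\sigma/2$ from every norm. By \eqref{weyl}, $X\in\mathcal U$ with probability $1-O(\gamma)$. In that case, for $\lambda\in\mathcal U$ and $R\ge2(L+\gamma)$, formula \eqref{secular} gives
$$|S_\varphi(\lambda)-S_\varphi(X)|\le\frac4{\gamma\sigma}\sum_{|\eta_j-X|\le R\sigma}r_j+2(L+\gamma)\sigma\sum_{|\eta_j-X|>R\sigma}\frac{r_j}{(\eta_j-X)^2}.$$
The first term is $o(\sqrt x)$ in probability, by Lemma~\ref{lem:light}. By Weyl's law, the second has mean $O((L+\gamma)\sqrt x/R)+o(1)$.

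Combine this with Lemma~\ref{lem:boole}. Outside an event of probability
\begin{equation}\label{exception}
O\Bigl(\eps+\gamma+\frac{L+\gamma}{\eps R}\Bigr)+o(1),
\end{equation}
the function $S_\varphi$ has constant sign on $\mathcal U$.

Between consecutive norms $S_\varphi$ increases from $-\infty$ to $+\infty$, so it is positive on $(\eta_j^\varphi,\eta_j)$. Suppose this interval is longer than $\gamma\sigma$ and comes within distance $L\sigma$ of $X$. Then it contains a point of $\mathcal U$. Thus a negative sign on $\mathcal U$ implies (i). In the same way, a positive sign implies (ii). Choosing $\eps$ and $\gamma$ small, and then $R$ large, makes \eqref{exception} arbitrarily small. \qed

\end{document}
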